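\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\cS}{\mathsf S}
\newcommand{\cP}{\mathsf P}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\epsilon}

\title{The adjacency graph of SLE$_\kappa$ bubbles is connected\\ up to and beyond $\kappa=6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call two complementary components (bubbles) of an SLE$_\kappa$ curve adjacent when their boundaries meet. We prove that the resulting graph is a.s.\ connected for every $\kappa\in(4,6.02]$. This was previously known for $\kappa\le 5.6158\ldots$, by work of Gwynne and Pfeffer. The new range includes the percolation interface SLE$_6$, whose range is therefore conformally removable by a theorem of Kavvadias, Miller and Schoug. It also shows that $6$ is not the threshold for connectivity.

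The proof uses the encoding of the curve by two independent $\kappa/4$-stable processes. We consider all paths of bubbles whose contact points are visited by the curve in chronological order. If these paths die out with a positive tail exponent, then many bubbles must be missed by them. Time reversal bounds the number of missed bubbles from above in terms of the same exponent, and the two bounds are incompatible.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Fix $\kappa\in(4,8)$, and let $\eta$ be a chordal SLE$_\kappa$ from $0$ to $\infty$ in the upper half-plane $\HH$. The connected components of $\HH\setminus\eta$ are the \emph{bubbles} of $\eta$. They are the vertices of the \emph{adjacency graph}, in which two bubbles are joined when their boundaries have a common point. Duplantier, Miller and Sheffield~\cite[Question 11.2]{DMS} asked whether this graph is connected.

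The answer depends on $\kappa$. Gwynne and Pfeffer~\cite{GP} proved that the graph is a.s.\ connected when $\kappa\le\kappa_0\approx5.6158$. Liu and Zhuang~\cite{LZ} proved that it is a.s.\ disconnected when $\kappa$ is close enough to $8$, and conjectured that there is a single transition point. They also mention an unpublished argument of Gwynne and Kavvadias showing that the set of $\kappa$ for which the graph is connected is open. None of these results decides the case $\kappa=6$, which describes the scaling limit of the critical percolation interface. Our main theorem covers this case.

\begin{thm}\label{main}
For each $\kappa\in(4,6.02]$, the adjacency graph of bubbles of chordal SLE$_\kappa$ is almost surely connected.
\end{thm}

In particular, the transition point conjectured in~\cite{LZ}, if it exists, is strictly larger than $6$. We do not determine it. The number $6.02$ is simply the point up to which we verify an explicit inequality, and we do not expect it to be optimal.

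Connectivity has two known consequences for the curve itself.

\begin{cor}\label{cor-main}
Let $\kappa\in(4,6.02]$. Almost surely:
\begin{enumerate}[label=(\roman*)]
\item every homeomorphism $\HH\to\HH$ which is conformal on $\HH\setminus\eta$ is conformal on $\HH$;
\item the points of $\eta$ which are on the boundary of no bubble form a totally disconnected set.
\end{enumerate}
\end{cor}
\begin{proof}
Kavvadias, Miller and Schoug~\cite[Theorem 1.1]{KMS} proved (i) for every $\kappa\in(4,8)$ at which the adjacency graph is a.s.\ connected. The proof of~\cite[Corollary 1.2]{GP} derives (ii) from the same hypothesis.
\end{proof}

Analogous connectivity questions have been studied, by other methods, for two-valued local sets of the Gaussian free field~\cite{AS} and for the SLE fan~\cite{DKM}.

\subsection{Approach and outline}

We take two ideas from~\cite{GP}. The first is to work with the pair of stable processes which encodes $\eta$~\cite{DMS}. The second is that, because of global cut points, it suffices to connect each bubble to bubbles formed arbitrarily late. Gwynne and Pfeffer do this with a single path, chosen in a Markovian way. We instead consider all \emph{monotone} paths at once, meaning those whose contact times are non-decreasing. This class is stable under taking subpaths and under time reversal. It is defined in Section~\ref{sec-loops}.

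Let $\theta$ be the moment exponent of the time at which the monotone paths from a given bubble die out. In Section~\ref{sec-reduce} we start from two touching bubbles and run the curve until one of them is completed. At that time some of the unfinished bubbles have been reached by monotone paths and the others have been missed. A telescoping argument bounds from below the contribution of each reached bubble to the tail of the lifetime. Combined with a stationarity argument, this shows that the missed bubbles have total weight at least of order $\theta$.

In Section~\ref{sec-reverse} we observe that a bubble is missed only if the monotone paths started from it \emph{backwards} in time die out. The reversed configuration has the same law, and hence the same exponent. This gives an upper bound of order $\theta^2$ for the same weight. Both bounds are explicit. In Section~\ref{sec-estimates} we check that they contradict each other for every possible $\theta>0$ when $\kappa\le6.02$. The estimate used for the upper bound also shows that the paths never die out when $\theta=0$. Section~\ref{sec-open} lists some questions left open.

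\subsection{Looptree interpretation}

The bubbles on each side of $\eta$ are the loops of a $\kappa/4$-stable looptree in the sense of~\cite{CK}, and $\eta$ is obtained by gluing the two looptrees along their contours. Our proof takes place entirely in this picture. Thus it shows that the loops of two glued independent $\alpha$-stable looptrees, as in~\cite[Corollary 1.3]{GP}, have a connected adjacency graph for all $\alpha\in(1,1.505]$.

\section{A stable process description of the bubbles}\label{sec-loops}

Throughout the paper we write
\[
\alpha=\frac\kappa4,\qquad a=\alpha-1,\qquad
\nu_s(v)=\frac{s\,v^{-1-s}}{\Gamma(1-s)},\qquad \nu=\nu_a,\qquad
c_s=\frac\alpha\pi\sin\frac{\pi s}\alpha .
\]
Note that $c_a=c_1$. We will often use the formulas
\begin{equation}\label{integrals}
\int_0^\infty(1-e^{-\lambda v})\nu_s(v)\,dv=\lambda^s,\qquad
\int_0^\infty\frac{t^{p-1}-t^{q-1}}{1-t^\alpha}\,dt=\frac\pi\alpha\Big(\cot\frac{\pi p}\alpha-\cot\frac{\pi q}\alpha\Big),
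\end{equation}
valid for $0<s<1$ and $0<p,q<\alpha$. The second formula also holds with $1$ in place of $\alpha$.

\subsection{Loops and stacks}

Let $(X_t)_{t\in\R}$ be the $\alpha$-stable L\'evy process with no negative jumps and $\E e^{-\lambda (X_t-X_0)}=e^{t\lambda^\alpha}$ for $t\ge0$. Its L\'evy measure $\Lambda$ satisfies $\Lambda((x,\infty))=\nu(x)$.

Each jump time $s$ \emph{opens} a \emph{loop} $b$, which \emph{closes} when $X$ first returns to $X_{s-}$. The \emph{times of $b$} are the times $t$ between its opening and closing at which $X_t=\inf_{[s,t]}X$. They carry the length measure $m_b([s,t])=X_s-\inf_{[s,t]}X$. We call the family $(m_b)$ a \emph{loop configuration}. It determines the jumps of $X$, and hence its increments.

A loop which is open at time $t$ occupies the interval of levels $(X_{s-},\inf_{[s,t]}X)$. These intervals are disjoint, and they form the \emph{stack} at time $t$. The configuration after time $t$ is determined by the stack and the later increments of $X$. Indeed, the remaining times of a loop with interval $(p,q)$ are those at which $X$ equals its running infimum since $t$ and lies in $[p,q]$.

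Let $\tau_u$ be the first time $t\ge0$ at which $X_t=X_0-u$. The loops opened during $[0,\tau_u]$, together with the measure $-d(\inf_{[0,t]}X)$ on this interval, form a \emph{forest of length $u$}.

We use the following known facts.
\begin{enumerate}[label=\textbf{(F\arabic*)}]
\item\label{F-stack} \emph{The law of the stack}~\cite[Section 3.1]{DLG}. A loop which is open at time $0$ has a \emph{past length} $m_b((-\infty,0])$ and a \emph{future length} $m_b([0,\infty))$. Read from the top of the stack downwards, these pairs are the jumps of a driftless two-dimensional subordinator with L\'evy density
\begin{equation}\label{mixture}
\frac{(p+q)^{-\alpha-1}}{\Gamma(-\alpha)}=\frac{\sin\pi a}\pi\int_0^\infty r^{a-1}\,r^2e^{-r(p+q)}\,dr
\end{equation}
and Laplace exponent $\Psi(\rho,\lambda)=(\rho^\alpha-\lambda^\alpha)/(\rho-\lambda)$. So the intervals of the stack are the gaps of a subordinator with L\'evy density $\nu$, and they cover almost every level below $X_0$. We call an independent stack with this law \emph{fresh}.

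\item\label{F-rev} \emph{Time reversal}~\cite[Corollary 3.1.6]{DLG}. Under the excursion measure of $X$ above its infimum, the loop configuration is invariant under time reversal. (In the notation of~\cite{DLG}, future and past lengths are the atoms of $\rho_t$ and $\eta_t$, and reversing $(\rho,\eta)$ gives the law of $(\eta,\rho)$.) A forest is a Poisson family of excursions, so it is invariant too. Zooming in at a uniform time of a forest gives the same for the configuration on $\R$.

\item\label{F-hit} \emph{First passage}~\cite[Chapters VII--VIII]{Ber}, \cite[Chapter 8]{Kyp}. We have $\E e^{-\lambda\tau_u}=e^{-u\lambda^{1/\alpha}}$, and $\E\tau_1^{-s/\alpha}=\Gamma(1+s)/\Gamma(1+s/\alpha)$ for $s>-1$. If $X_0=z$, then
\begin{equation}\label{resolvent}
\E\int_0^{\tau_z}e^{-\rho^\alpha t-\mu X_t}\,dt=\frac{e^{-\rho z}-e^{-\mu z}}{\mu^\alpha-\rho^\alpha}.
\end{equation}

\item\label{F-cut} \emph{Simultaneous minima}~\cite{Haw}. Let $Y$ be an independent copy of $X$. The times $t\ge0$ at which both processes equal their running infima since time $0$ form an unbounded closed set. Indeed, this set is the intersection of two independent stable regenerative sets of index $1/\alpha>1/2$.
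\end{enumerate}

By \ref{F-rev}, the reversed configuration is encoded by a copy of $X$. Reversing that copy gives a process $L$, distributed as $-X$, which we call the \emph{closing process} of the configuration. Its jumps occur at the closing times of the loops. If a loop closes at time $t$, its earlier times are the $\sigma<t$ with $L_t\le L_\sigma=\inf_{[\sigma,t)}L$. The configuration after a given time is determined by the increments of $L$ after that time. The loops which are open at that time close at the jumps of the subsequent running infimum of $L$, and the sizes of these jumps are their past lengths.

\subsection{The encoding of SLE}

From now on we have two independent loop configurations, called \emph{left} and \emph{right}. They are encoded by $X$ and $Y$, and their closing processes are $L$ and $R$. The following result is the only fact about SLE that we need. It is due to Duplantier, Miller and Sheffield~\cite{DMS}; see~\cite[Theorem 2.1 and Example 2.3]{GP} for this formulation.

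\begin{thm}\label{encoding}
One can parametrize $\eta$ and couple it with $(L,R)$ so that the bubbles formed on the left (resp.\ right) of $\eta$ correspond bijectively to the left (resp.\ right) loops closing at positive times. If $t\ge0$ is a time of a loop, then $\eta(t)$ is on the boundary of the corresponding bubble.
\end{thm}

In particular, two loops with a common positive time correspond to adjacent bubbles.

\subsection{Monotone paths}

\begin{defn}
A \emph{monotone path} is a finite sequence of loops $b_0,\dots,b_n$ from alternating sides, together with \emph{contact times} $0\le t_1\le\dots\le t_n$ such that $t_i$ is a time of both $b_{i-1}$ and $b_i$. Given some loops designated as \emph{sources}, we say that $b$ is \emph{reached} if there is a monotone path from a source to $b$. It is \emph{reached by time $t$} if the contact times can be taken to be at most $t$.
\end{defn}

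We use two initial conditions.
\begin{itemize}
\item In $\cS(z)$ we have $X_0=z$ and $Y_0=0$. The left stack consists of a source with interval $(0,z)$, with a fresh stack below it. The right stack is fresh.
\item In $\cP(z,v)$ we have $X_0=z$ and $Y_0=v$. There are two sources, with intervals $(0,z)$ on the left and $(0,v)$ on the right, and a fresh stack below each.
\end{itemize}
In either case, the \emph{lifetime} is the supremum of the closing times of the reached loops, minus the last closing time of a source. We denote it by $D_z$ or $D_{z,v}$. By scaling, $D_z$ has the law of $z^\alpha D_1$. By \ref{F-cut}, $\PP(D_1>0)>0$.

\begin{thm}\label{path}
If $\kappa\in(4,6.02]$, then $D_1=\infty$ almost surely.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{path}]
Fix a rational $q>0$ and integers $j,m\ge1$. In one of the stacks at time $q$, consider the $j$th loop whose future length $z$ exceeds $1/m$. From the first time after $q$ which belongs to this loop, the configuration is a copy of $\cS(z)$, up to exchanging left and right. Here we use \ref{F-stack} and the independence of the two sides. Every loop closing at a positive time arises for some $(q,j,m)$. Hence a.s.\ each such loop is joined by monotone paths to loops which close arbitrarily late.

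Let $\sigma$ be the first simultaneous minimum of $X$ and $Y$, in the sense of \ref{F-cut}, after an integer time $n\ge1$. The levels $X_\sigma$ and $Y_\sigma$ are independent of the stacks at time $0$. So a.s.\ they lie in the intervals of two loops $b_L$ and $b_R$ of these stacks. These two loops share the time $\sigma$, and no other loop has times in both $[0,\sigma]$ and $[\sigma,\infty)$. Therefore a monotone path from a loop closing in $(0,n)$ to a loop closing after $\sigma$ contains $b_L$ or $b_R$. It follows that all bubbles formed before time $n$ are in one component of the adjacency graph. Let $n\to\infty$.
\end{proof}

\section{Reducing to an estimate for missed bubbles}\label{sec-reduce}

\subsection{The exponent and two comparison lemmas}

Define
\[
\theta=\sup\big(\{0\}\cup\{s>0:\E D_1^{s/\alpha}<\infty\}\big).
\]
We do not know that the tail of $D_1$ is regularly varying, so we measure it with the following test functions.

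\begin{defn}
Let $0\le s<a$. A \emph{gauge of exponent $s$} is a sequence of non-decreasing subadditive functions $g_n$ on $[0,\infty]$ with $g_n(0)=0$ and $\E g_n(D_1)=1$, such that
\[
\lambda^{s_n^-}g_n(t)\le g_n(\lambda^\alpha t)\le\lambda^{s_n^+}g_n(t)\qquad(\lambda\ge1),
\]
where $s_n^\pm\to s$, $s_n^-\ge0$ and $s^*:=\sup_n s_n^+<a$.
\end{defn}

For any gauge,
\begin{equation}\label{gauge}
\E g_n(D_z)\to z^s\qquad\text{and}\qquad \E g_n(D_z)\le1+z^{s^*}.
\end{equation}
Moreover, the function
\[
H(z,v)=\liminf_{n\to\infty}\E g_n(D_{z,v})
\]
is homogeneous of degree $s$.

In $\cP(z,v)$, let $\zeta$ be the first time at which $X$ or $Y$ hits $0$, i.e., at which a source closes. Let $\mathcal O$ be the set of loops whose intervals $(p_b,q_b)$ at time $\zeta$ lie above level $0$. These loops are all on the same side, and they include the surviving source. The two sides are independent, so by \ref{F-stack} their intervals cover almost all of $(0,X_\zeta+Y_\zeta)$.

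\begin{lem}\label{compare}
\begin{enumerate}[label=(\roman*)]
\item Given the configuration up to time $\zeta$, the lifetime $D_{z,v}$ is at most a random variable with the law of $D_{X_\zeta+Y_\zeta}$.
\item For every gauge of exponent $s>0$,
\[
H(z,v)\ge\E\sum_{b\in\mathcal O}(q_b^s-p_b^s)\one\{b\text{ is reached by time }\zeta\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Condition on the configuration up to time $\zeta$, and suppose by symmetry that $Y_\zeta=0$ and $X_\zeta=x$. If we merge the loops of $\mathcal O$ into a single source, the configuration after $\zeta$ becomes a copy of $\cS(x)$.

(i) Take a monotone path in $\cP(z,v)$ to a loop which closes after both sources. Consider the last loop of the path which is a source or was opened during $(0,\zeta]$. The later loops of the path have no times in $[0,\zeta)$. Also, $\zeta$ is a.s.\ not a time of a left loop, since $X$ is independent of $Y$. So the loop we chose belongs to $\mathcal O$, and the rest of the path is a monotone path in $\cS(x)$.

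(ii) For $0\le p<q\le x$, define $D[p,q]$ like the lifetime in $\cS(x)$, but using only paths which leave the source at a level in $[p,q]$ and do not return to it. Put $D[0,0]=0$. Then
\[
D[0,q]=D[0,p]\vee D[p,q].
\]
The paths counted in $D[0,q]$ use only times after $X$ hits $q$. The right stack at that time is fresh, so $D[0,q]$ has the law of $D_q$.

Let $(p_i,q_i)$ be the intervals of finitely many loops of $\mathcal O$ reached by time $\zeta$, in increasing order. Concatenating paths gives $D_{z,v}\ge D[p_i,q_i]$ for each $i$. We claim that
\[
g_n(D_{z,v})\ge\sum_i\big(g_n(D[0,q_i])-g_n(D[0,p_i])\big).
\]
Indeed, let $j$ be the last index with a non-zero term, if there is one. Then $D[0,q_j]=D[p_j,q_j]$, and by telescoping the sum is at most $g_n(D[0,q_j])$. Now take conditional expectations and use \eqref{gauge}. Exhausting the reached loops and applying Fatou's lemma gives (ii).
\end{proof}

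The next lemma comes from the fact that a fresh stack is still fresh after an initial portion has been removed.

\begin{lem}\label{flux}
For every gauge of exponent $s>0$,
\[
\int_0^\infty(H(1,v)-1)\,\nu(v)\,dv\le0,
\]
and the negative part of the integrand is integrable.
\end{lem}

\begin{proof}
Fix $p\in(a,1)$. Let $M(v)$ be the amount by which the running infimum of $X$ has decreased when $Y$ has first decreased by $v$. By \ref{F-hit} and scaling, $\E M(v)^p=Kv^p$ with $K<\infty$. Hence
\begin{equation}\label{small}
\E(1-M(v))_+^s\ge1-Kv^p .
\end{equation}
Keeping only the left source in Lemma~\ref{compare}(ii), we get $H(1,v)\ge(1-Kv^p)_+$. This gives the integrability.

Now consider $\cS(1)$, and fix $\delta,\ep>0$. Run the subordinator which defines the right stack for time $\ep$. Let $E$ be the event that it makes a jump larger than $\delta$. Then $\PP(E)\sim\ep\int_\delta^\infty\nu$ as $\ep\to0$.

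On $E^c$, let $\sigma$ be the sum of its jumps. Wait until $Y$ hits $-\sigma$, and then until $X$ returns to its running infimum. If $M(\sigma)<1$, we now see a copy of $\cS(1-M(\sigma))$, whose lifetime is at most $D_1$. Note that $\E[\sigma^p;E^c]\le\ep\int_0^\delta v^p\nu(v)\,dv$.

On $E$, let $v$ be the first jump larger than $\delta$, and let $\sigma$ be the sum of the earlier jumps. Wait for the first simultaneous minimum of $X$ and $Y$ after $Y$ hits $-\sigma$. Write $X=1-\xi_1$ and $Y=-\sigma-\xi_2$ at that time. Given $E$, the pair $(\xi_1,\xi_2)$ is independent of $v$. It tends to $0$ in probability as $\ep\to0$, by \ref{F-cut} and scaling. If $\xi_1<1$ and $\xi_2<v$, the source touches the loop of length $v$ at this time. We then see a copy of $\cP(1-\xi_1,v-\xi_2)$, whose lifetime is at most $D_1$.

By \eqref{gauge}, \eqref{small} and Fatou's lemma,
\[
1\ge\PP(E^c)-K\ep\int_0^\delta v^p\nu(v)\,dv+\E\big[H(1-\xi_1,v-\xi_2);\,E,\ \xi_1<1,\ \xi_2<v\big].
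\]
In the last term, substitute $v=(1-\xi_1)v'+\xi_2$ and use the homogeneity of $H$. Subtract $1$, divide by $\ep$ and let $\ep\to0$. Since $\nu$ is continuous, Fatou's lemma gives
\[
\int_\delta^\infty(H(1,v)-1)\nu(v)\,dv\le K\int_0^\delta v^p\nu(v)\,dv .
\]
Finally let $\delta\to0$.
\end{proof}

\subsection{A first bound on the exponent}

We first keep only the surviving source in Lemma~\ref{compare}(ii). This plays the role of the single path in~\cite{GP}.

\begin{lem}\label{apriori}
We always have $\theta<a$. If $a\le0.4$, then $\theta=0$. If $0.4<a\le0.505$, then $a-\theta\ge0.318$.
\end{lem}

\begin{proof}
Let $0<s<\theta\wedge a$, and use the constant gauge $g_n(t)=t^{s/\alpha}/\E D_1^{s/\alpha}$. Let $H_0(z,v)$ be the $s$th moment of the future length of the surviving source at time $\zeta$. By Lemmas~\ref{compare} and~\ref{flux} and homogeneity,
\[
\int_0^\infty(H_0(z,v)-z^s)\nu(v)\,dv\le0\qquad\text{for all }z>0.
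\]
We integrate this against $e^{-z}dz$ and write $\nu(v)=\frac{\sin\pi a}{\pi}\int_0^\infty q^{a-1}\,qe^{-qv}dq$. Fubini's theorem applies by \eqref{small}.

Suppose $z$ and $v$ are independent exponential variables with rates $1$ and $q$, and let $p(q)$ be the probability that the left source closes first. By lack of memory, the mean of $H_0(z,v)$ is $\Gamma(1+s)(1-p(q)+p(q)q^{-s})$. Thus
\[
\int_0^\infty q^{a-1}(q^{-s}-1)p(q)\,dq\le0.
\]
Now $p(q)=\PP\big(q<(\ee'/\ee)(\tau_1'/\tau_1)^{1/\alpha}\big)$, where $\ee,\ee'$ are standard exponential variables, $\tau_1'$ is a copy of $\tau_1$, and all four are independent. By \ref{F-hit}, for $0<r<1$,
\[
\int_0^\infty q^{r-1}p(q)\,dq=\alpha\pi f_\alpha(r),\qquad f_\alpha(r):=\frac{\sin(\pi r/\alpha)}{\sin^2\pi r}.
\]
Therefore $f_\alpha(a-s)\le f_\alpha(a)$ whenever $0<s<\theta\wedge a$. Since $f_\alpha(0+)=\infty$, we get $\theta<a$.

For $0<x<y$, the ratio $\sin(\lambda x)/\sin(\lambda y)$ is increasing in $\lambda\in(0,\pi/y)$. So if $a\le0.505$, the function $f=f_{1.505}$ also satisfies $f(a-s)\le f(a)$ for $0<s<\theta$. This function is strictly log-convex, because $\alpha\sin(\pi r/\alpha)\ge\sin\pi r$ for $\alpha\ge1$. We have $(\log f)'(0.4)<-0.1$, so $f$ is strictly decreasing on $(0,0.4]$. This proves the second claim. We also have $f(0.318)>0.871>f(0.505)$, so $f(a)<f(0.318)$ for $0.4<a\le0.505$. This proves the third.
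\end{proof}

From now on we use a gauge of exponent $\theta$ with an extra property. Choose $\delta_n\downarrow0$ with $\theta+\delta_1<a$, and put $s_n^+=\theta+\delta_n$ and $s_n^-=(\theta-\delta_n)_+$. Let $g_n(t)$ be the multiple of
\[
\min\big(t^{s_n^+/\alpha},\,M_n\,t^{s_n^-/\alpha}\big)
\]
which satisfies $\E g_n(D_1)=1$. By the definition of $\theta$, the displayed function has finite mean at $D_1$, and we can choose $M_n$ so that this mean exceeds $n$. Then $(g_n)$ is a gauge, and
\begin{equation}\label{negligible}
\E g_n(Z)\to0\qquad\text{whenever }\E Z^{s^*/\alpha}<\infty .
\end{equation}

\subsection{The weight of the missed bubbles}

In $\cP(z,v)$, put
\[
V(z,v)=\E(X_\zeta+Y_\zeta)^\theta .
\]
For $\theta>0$, let
\[
\cM(z,v)=\E\Big[\one\{Y_\zeta=0\}\sum_{b\in\mathcal O}(q_b^\theta-p_b^\theta)\one\{b\text{ is not reached by time }\zeta\}\Big]
\]
be the weight of the missed left loops. Lemma~\ref{compare}(ii) says that $H(z,v)\ge V(z,v)-\cM(z,v)-\cM(v,z)$. Hence Lemma~\ref{flux} gives
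\begin{equation}\label{lower}
\int_0^\infty(V(1,v)-1)\nu(v)\,dv\ \le\ \overline{\cM}:=\int_0^\infty\big(\cM(1,v)+\cM(v,1)\big)\nu(v)\,dv .
\end{equation}
The left side can be computed exactly.

\begin{lem}\label{Vformula}
For $0<\theta<s<1$, the following integral converges absolutely, and
\[
j(s):=\int_0^\infty(V(1,v)-1)\nu_s(v)\,dv
=\frac{\theta\,\Gamma(s-\theta)}{\Gamma(1-\theta)}\,\frac{\cos(\pi(s-\theta/2)/\alpha)}{\cos(\pi\theta/2\alpha)} .
\]
\end{lem}

\begin{proof}
Let $P_t(z)=\E[X_t^\theta;\,t<\tau_z]$ with $X_0=z$. Splitting according to which process hits $0$ first gives
\[
V(1,v)-1=\big(\E P_{\tau_v}(1)-1\big)+\E P_{\tau_1}(v).
\]
The first term is non-positive by Jensen's inequality, and the second is non-negative. Let $j_1$ and $j_2$ be their integrals against $\nu_s$, and put $K=\theta\Gamma(s-\theta)/\Gamma(1-\theta)$. Writing $x^\theta=\int(1-e^{-\mu x})\nu_\theta(\mu)d\mu$ and using \eqref{resolvent}, we get
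\begin{equation}\label{Plaplace}
\int_0^\infty\rho^\alpha e^{-\rho^\alpha t}P_t(z)\,dt
=\int_0^\infty\Big(1-e^{-\mu z}+\mu^\alpha\,\frac{e^{-\mu z}-e^{-\rho z}}{\mu^\alpha-\rho^\alpha}\Big)\nu_\theta(\mu)\,d\mu .
\end{equation}

The measure $\int\nu_s(v)\PP(\tau_v\in dt)\,dv$ is the L\'evy measure with Laplace exponent $\lambda^{s/\alpha}$. Its density is $c_s\int_0^\infty\rho^{s-1}\rho^\alpha e^{-\rho^\alpha t}d\rho$. Substituting $\mu=\rho r$ and using \eqref{integrals}, we obtain
\begin{align*}
j_1&=c_s\iint\rho^{s-1}\mu^\alpha\,\frac{e^{-\mu}-e^{-\rho}}{\mu^\alpha-\rho^\alpha}\,\nu_\theta(\mu)\,d\mu\,d\rho
=Kc_s\int_0^\infty\frac{r^{\alpha-s-1}-r^{\alpha-\theta-1}}{r^\alpha-1}\,dr\\
&=K\sin\frac{\pi s}\alpha\Big(\cot\frac{\pi s}\alpha-\cot\frac{\pi\theta}\alpha\Big).
\end{align*}

By scaling, $\int P_t(v)\nu_s(v)\,dv=\beta\,t^{-(s-\theta)/\alpha}$ for a constant $\beta$. Integrating \eqref{Plaplace} at $\rho=1$ against $\nu_s$ gives
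\[
\beta\,\Gamma\Big(1-\frac{s-\theta}\alpha\Big)=\int_0^\infty\frac{\mu^\alpha-\mu^s}{\mu^\alpha-1}\,\nu_\theta(\mu)\,d\mu
=\frac{\theta}{\Gamma(1-\theta)}\,\frac\pi\alpha\Big(\cot\frac{\pi(s-\theta)}\alpha+\cot\frac{\pi\theta}\alpha\Big).
\]
By \ref{F-hit} and the reflection formula, $j_2=\beta\,\E\tau_1^{-(s-\theta)/\alpha}=K\sin(\pi s/\alpha)/\sin(\pi\theta/\alpha)$. Adding $j_1$ and $j_2$ gives the result.
\end{proof}

To state the outcome of our upper bound for $\overline{\cM}$, we need two definitions. First, for $0<k<1$ put
\[
e_k(x,y)=x^{-k}\nu(y)+y^{-k}\nu(x).
\]
Start $(L,R)$ from $(x,y)\in(0,\infty)^2$, and let $\omega$ be its exit time from this quadrant. Let $C(a,k)\le\infty$ be the least constant such that
\begin{equation}\label{green}
\E\int_0^\omega e_k(L_t,R_t)\,dt\le C(a,k)\,(x+y)^{-k}\qquad\text{for all }x,y>0.
\end{equation}
Second, for $0<d<a$ with $a+2d/3<1$, put
\begin{align}
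F(z)&=\frac{\cos\big(\frac\pi\alpha(\frac{a+d}2-z)\big)}
{\sin\frac{\pi z}\alpha\,\sin\frac{\pi(a-z)}\alpha\,\sin^2\pi(d-z)\,\sin\pi(a+d-z)\,\sin\pi(2d-z)},\label{defF}\\
\Phi(a,d)&=\frac{\alpha\sin\frac\pi\alpha\,\sin\pi a\,\sin\pi d\,\sin\frac{\pi d}\alpha\,\sin\frac{\pi(a-d)}\alpha}{2\cos\frac{\pi(a+d)}{2\alpha}}\int_\R\Big|F\Big(\frac d3+iy\Big)\Big|\,dy .\label{defPhi}
\end{align}

\begin{prop}\label{criterion}
Let $\kappa\in(4,8)$.
\begin{enumerate}[label=(\roman*)]
\item If $\theta=0$, then $D_1=\infty$ almost surely.
\item If $\theta>0$ and $d=a-\theta$ satisfies $a+2d/3<1$, then $C(a,1-d)\,\Phi(a,d)\ge1$.
\end{enumerate}
\end{prop}

\begin{prop}\label{numerics}
If $0.4\le a\le0.505$ and $0.318\le d<a$, then $C(a,1-d)\le1.13$ and $\Phi(a,d)\le0.877$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{path}]
The condition $\kappa\le6.02$ means $a\le0.505$. Suppose $\theta>0$. By Lemma~\ref{apriori}, Proposition~\ref{numerics} applies with $d=a-\theta$. Since $1.13\times0.877<1$, this contradicts Proposition~\ref{criterion}(ii). Hence $\theta=0$, and Proposition~\ref{criterion}(i) applies.
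\end{proof}

\section{Proof of Proposition~\ref{criterion}}\label{sec-reverse}

The proof has three steps. We bound the probability that the paths from a source die out early. We then reverse time to bound $\overline{\cM}$ by an integral of this probability. Finally, we compute the integral by Mellin inversion.

\subsection{The probability of dying out early}

Lay the past lengths of a fresh stack end to end on $[0,\infty)$, starting from the top of the stack. Let $\ee$ be an independent standard exponential variable. For $h\ge0$, let $W_h$ be the total future length of the loops whose past intervals meet $[h,h+\ee]$. Put $W=W_0$.

\begin{lem}\label{Wlemma}
For $0<s<a$ and $h\ge0$,
\[
\E W_h^s\ge\E W^s=\frac{s}{\Gamma(1-s)}\,\frac\pi\alpha\,\frac{\sin(\pi a/\alpha)}{\sin(\pi s/\alpha)\sin(\pi(a-s)/\alpha)} .
\]
\end{lem}

\begin{proof}
Mark each loop of past length $p$ with probability $1-e^{-p}$. Then $W$ is the total future length up to and including the first marked loop. By \ref{F-stack},
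\begin{equation}\label{Wlaplace}
\phi:=\E e^{-\lambda W}=\frac{\Psi(1,\lambda)-\Psi(0,\lambda)}{\Psi(1,\lambda)}=1-\frac{\lambda^a-\lambda^\alpha}{1-\lambda^\alpha}.
\end{equation}
The formula for $\E W^s$ follows from \eqref{integrals}.

For the inequality, it suffices to show that $\E e^{-\lambda W_h}\le\phi$ for $h>0$. By \eqref{mixture}, we can give each loop a parameter $r$, conditionally on which its two lengths are independent exponential variables with rate $r$. Condition on the left endpoint $h-x$ of the past interval containing $h$. The parameter of that loop then has density proportional to $r^{a-1}e^{-rx}$. Given $r$, the loop also covers $h+\ee$ with probability $1/(r+1)$. Otherwise an independent copy of $W$ is added to its future length. So the conditional mean of $e^{-\lambda W_h}-\phi$ is
\[
\Delta(r)=\frac r{r+\lambda}\,\frac{1+r\phi}{r+1}-\phi=\frac{r\,(1-(1+\lambda)\phi)-\lambda\phi}{(r+\lambda)(r+1)} .
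\]
By \eqref{mixture} and \eqref{Wlaplace},
\[
\frac{\sin\pi a}\pi\int_0^\infty r^{a-1}\Delta(r)\,dr=\Psi(1,\lambda)-\Psi(0,\lambda)-\phi\,\Psi(1,\lambda)=0.
\]
The function $\Delta$ is negative near $0$ and changes sign only once. Since $e^{-rx}$ is decreasing, $\int r^{a-1}e^{-rx}\Delta(r)\,dr\le0$.
\end{proof}

Now consider $\cS(u)$, and let $\tau$ be the closing time of the source. The right configuration has a closing process $R$, which we normalize by $R_0=0$. The left configuration consists of a forest of length $u$, followed by an independent configuration with a fresh stack. Let $(L_t)_{t\ge\tau}$ be the closing process of the latter, with $L_\tau=0$. We use the filtration generated by the forest and by $L$ and $R$ up to time $t$, with the usual augmentation.

Let $t\ge\tau$. A time $\sigma\in[0,t]$ is \emph{exposed on the right} at time $t$ if $R_\sigma=\inf_{[\sigma,t]}R$. It is \emph{exposed on the left} if $\sigma\ge\tau$ and $L_\sigma=\inf_{[\sigma,t]}L$. If a loop closes after $t$, all its times in $[0,t]$ are exposed on its own side.

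We say that the source is \emph{active} at time $t$ if there exist
\begin{itemize}
\item a monotone path from the source to a loop $b$, all of whose loops close by time $t$, and
\item a time of $b$, no earlier than any contact time of the path, which is exposed at time $t$ on the side opposite to $b$.
\end{itemize}
This event is determined at time $t$. If the source is inactive at time $t$, then no loop closing after $t$ is reached, as one sees by considering the first such loop on a path. The source then stays inactive. Hence
\[
S=\inf\{t\ge\tau:\text{the source is inactive at time }t\}
\]
is a stopping time, and every reached loop closes by time $S$. Conversely, if $D_u<\infty$ then $S<\infty$, because $L$ and $R$ are unbounded below. Let
\[
I=-\inf_{[0,S]}R,
\]
which is infinite exactly when $S=\infty$. We write $\E_u$ for expectation in $\cS(u)$.

\begin{lem}\label{death}
For all $u,\rho>0$,
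\[
\E_u e^{-\rho I}\le\frac{\E V(u,W/\rho)-u^\theta}{\E(W/\rho)^\theta}.
\]
\end{lem}

\begin{proof}
Let $\tau'$ be the first time at which $R<-\ee/\rho$. Declare the right loops which are open at time $0$ and close by time $\tau'$ to be extra sources. Their total future length has the law of $W/\rho$, and the stack below them is fresh. By \ref{F-hit} and Lemma~\ref{Wlemma}, both $\tau$ and $\tau'$ satisfy the moment condition in \eqref{negligible}.

Let $T$ and $\widehat T$ be the suprema of the closing times of the loops reached without and with the extra sources. Since $T\ge D_u$,
\begin{equation}\label{death1}
\liminf_n\E g_n(T)\ge u^\theta .
\end{equation}
Merging the extra sources into one loop gives a copy of $\cP(u,W/\rho)$, so $\widehat T\le\tau+\tau'+D_{u,W/\rho}$. By Lemma~\ref{compare}(i), subadditivity, \eqref{gauge} and \eqref{negligible},
\begin{equation}\label{death2}
\limsup_n\E g_n(\widehat T)\le\E V(u,W/\rho).
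\end{equation}
Dominated convergence applies here because $X+Y$ stopped at $\zeta$ is a non-negative martingale, so that $\E(X_\zeta+Y_\zeta)^{s^*}\le\E(u+W/\rho)^{s^*}<\infty$.

The event $A=\{I<\ee/\rho\}$ has probability $\E_ue^{-\rho I}$, and on it $T\le S<\tau'$. Condition on $A$ and on the past at time $S$. The increments of $(L,R)$ after $S$ are independent of this information, so both stacks at time $S$ are fresh. Also, $\ee'=\ee-\rho I$ is a standard exponential variable. The extra sources which close after $S$ are the right loops whose past intervals at time $S$ meet $[h,h+\ee'/\rho]$, where $h=R_S+I$. They are consecutive in the stack, and their total future length has the law of $W_{\rho h}/\rho$.

Merge these loops and start from their first time after $S$. This gives a copy of $\cS(W_{\rho h}/\rho)$ with left and right exchanged, whose lifetime $D'$ is at most $\widehat T$. Therefore
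\[
g_n(\widehat T)\ge g_n(T)-g_n(\tau')+\one_A\,g_n(D').
\]
By \eqref{gauge}, Fatou's lemma and Lemma~\ref{Wlemma}, $\liminf_n\E[g_n(D');A]\ge\PP(A)\,\E(W/\rho)^\theta$. Combining this with \eqref{death1} and \eqref{death2} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}(i)]
If $\theta=0$ then $V\equiv1$, so Lemma~\ref{death} gives $I=\infty$ a.s. Hence $S=\infty$ and $D_u=\infty$ a.s.
\end{proof}

\subsection{Running the configuration backwards from a missed bubble}

For the rest of this section, assume $\theta>0$. Put $d=a-\theta$, $k=1-d$ and $C=C(a,k)$. We may assume $C<\infty$.

Let $U$ be independent of $W$, with density $\int_0^\infty\nu(u+r)e^{-r}dr$ at $u>0$. This is a mixture of exponential laws whose rate $q$ has the probability density $\frac{\sin\pi a}\pi q^{a-1}/(1+q)$. Hence
\begin{equation}\label{Umoments}
\E U^p=\Gamma(1+p)\,\frac{\sin\pi a}{\sin\pi(a-p)}\qquad(a-1<p<a).
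\end{equation}
Define
\[
Q(t)=\frac{\E V(U,W/t)-\E U^\theta}{\E(W/t)^\theta},\qquad w(t)=\frac{t-t^k}{t-1}.
\]
Note that $Q\ge0$ by Lemma~\ref{death}.

\begin{lem}\label{reverse}
We have
\[
\overline{\cM}\le C\,c_1\,\frac{\theta\,\Gamma(d)}{\Gamma(1-\theta)}\int_0^\infty w(t)\,Q(t)\,\frac{dt}t .
\]
\end{lem}

\begin{proof}
\emph{Step 1: changing the variable which fixes the scale.}
Let $b$ be a loop counted in $\cM(z,v)$. It is not a source, so it opens at some time $s\in(0,\zeta)$. Let $t$ be its last time before $\zeta$, and let $u=m_b([s,t])$.

Fix $\chi\ge0$ with $\int_0^\infty\chi(r)\,dr/r=1$. Since $\cM$ is homogeneous of degree $\theta$ and $k+a=1+\theta$,
\[
\overline{\cM}=\iint\big(\chi(z)z^{-k}\nu(v)+\chi(v)v^{-k}\nu(z)\big)\,\cM(z,v)\,dz\,dv .
\]
Without its factor $\chi$, each of the two terms defines a scale-invariant measure on configurations with a marked loop $b$. Insert $1=\int\chi(u/r)\,dr/r$, rescale lengths by $1/r$, and then integrate over $r$. This replaces $\chi(z)$ and $\chi(v)$ by $\chi(u)$. Thus $\overline{\cM}$ is the integral against $e_k(z,v)\,dz\,dv$ of the expectation defining $\cM(z,v)$, with each loop given the extra weight $\chi(u)$.

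\emph{Step 2: decomposing at the times $s$ and $t$.}
Let $x=X_{s-}$ and $y=Y_t$, and let $\ell$ be the size of the jump at $s$. Then $(p_b,q_b)=(x,x+\ell-u)$. Between $s$ and $t$, the left configuration is a forest of length $u$. At time $t$, the process $X$ begins an excursion above its current level, and this excursion lasts until after $Y$ hits $0$. By \ref{F-hit}, excursions of duration greater than $r$ occur at rate $r^{-1/\alpha}/\Gamma(1-1/\alpha)$ per unit of $u$. So the required excursion occurs at rate
\[
\frac{\E\tau_y^{-1/\alpha}}{\Gamma(1-1/\alpha)}=\frac{c_1}y .
\]
Apply the compensation formula to the jumps of $X$ and then to these excursions. The sum over $b$ becomes an integral against $ds\,\Lambda(d\ell)\,\one\{u<\ell\}\,du\;c_1/y$, restricted to the event that $X$ and $Y$ stay positive up to time $t$. Whether $b$ is reached by time $\zeta$ is determined by the configuration on $[0,t]$, and it does not depend on $\ell$. We can therefore integrate out $\ell$, using
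\[
\int_u^\infty\big((x+\ell-u)^\theta-x^\theta\big)\Lambda(d\ell)=\theta\int_0^\infty(x+r)^{\theta-1}\nu(u+r)\,dr .
\]

\emph{Step 3: reversing time.}
Extend the increments of $X$ and $Y$ independently to negative times, and read the configuration backwards from time $t$. By \ref{F-rev}, the result is a copy of $\cS(u)$ with source $b$. The source closes at time $\tau=t-s$, so the integral over $s>0$ becomes an integral over $t>\tau$. The closing processes $L$ and $R$ are the time reversals of $X-x$ and $Y-y$. In particular $z=x+L_t$ and $v=y+R_t$, and we may replace $dz\,dv$ by $dx\,dy$.

Suppose that the source of the reversed configuration is active at time $t$. In the original direction, an exposed time is a time at which $X$ or $Y$ equals its running infimum since time $0$. It is therefore a time of one of the two sources of $\cP(z,v)$. Reversing the path in the definition of activity gives a monotone path from that source to $b$, with contact times in $[0,t]$. So if $b$ is missed, then $S\le t$. We conclude that
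\[
\overline{\cM}\le\theta c_1\int\chi(u)\,\nu(u+r)\,\frac{(x+r)^{\theta-1}}y\;
\E_u\Big[\one\{S<\omega\}\int_S^\omega e_k(x+L_t,y+R_t)\,dt\Big]\,du\,dr\,dx\,dy ,
\]
where $\omega$ is now the first time at which $x+L\le0$ or $y+R\le0$.

\emph{Step 4: integrating over $x$ and $y$.}
By the strong Markov property at $S$ and \eqref{green}, the time integral may be replaced by $C(x+L_S+y+R_S)^{-k}$. On $\{S<\omega\}$ we can write $x=x'-\inf_{[\tau,S]}L$ and $y=y'+I$ with $x',y'>0$. Then
\[
x\ge x',\qquad x+L_S\ge x',\qquad y+R_S\ge y'.
\]
The time $S$ does not depend on $(x,y)$, so we may change variables inside the expectation. This gives
\[
\overline{\cM}\le\theta c_1C\int\chi(u)\,\nu(u+r)\,(x'+r)^{\theta-1}\,\E_u\big[(y'+I)^{-1}\big]\,(x'+y')^{-k}\,du\,dr\,dx'\,dy' .
\]
Now use the identities
\begin{gather*}
(x'+r)^{\theta-1}=\int_0^\infty\frac{\mu^{-\theta}e^{-\mu(x'+r)}}{\Gamma(1-\theta)}\,d\mu,\qquad
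\frac1{y'+I}=\int_0^\infty e^{-\rho(y'+I)}d\rho,\\
\iint e^{-\mu x'-\rho y'}(x'+y')^{-k}\,dx'\,dy'=\Gamma(d)\,\frac{\mu^{-d}-\rho^{-d}}{\rho-\mu}=\Gamma(d)\,\frac{\mu^{-d}\,w(\rho/\mu)}{\rho}.
\end{gather*}
Substitute $\rho=\mu t$, $u=u'/\mu$ and $r=r'/\mu$. By scaling, $\E_ue^{-\rho I}=\E_{u'}e^{-tI}$. The integral over $\mu$ becomes $\int\chi(u'/\mu)\,d\mu/\mu=1$, and we are left with
\[
\overline{\cM}\le C\,c_1\,\frac{\theta\,\Gamma(d)}{\Gamma(1-\theta)}\int_0^\infty w(t)\Big(\iint\nu(u'+r')e^{-r'}\,\E_{u'}e^{-tI}\,du'\,dr'\Big)\frac{dt}t .
\]
By Lemma~\ref{death}, the inner integral is at most $Q(t)$.
\end{proof}

\subsection{Computing the integral}

\begin{proof}[Proof of Proposition~\ref{criterion}(ii)]
Combine \eqref{lower}, Lemma~\ref{Vformula} at $s=a$, and Lemma~\ref{reverse}. After cancelling $\theta\Gamma(d)/\Gamma(1-\theta)$, we get
\begin{equation}\label{combined}
\frac{\cos(\pi(a+d)/2\alpha)}{\cos(\pi\theta/2\alpha)}\le C\,c_1\int_0^\infty w(t)\,Q(t)\,\frac{dt}t .
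\end{equation}
Let $\theta<s<a\wedge k$. By the homogeneity of $V$, followed by Lemmas~\ref{Vformula} and~\ref{Wlemma} and \eqref{Umoments},
\begin{align*}
\int_0^\infty t^{s-\theta-1}Q(t)\,dt&=\frac{\Gamma(1-s)}s\,j(s)\,\frac{\E U^{\theta-s}\,\E W^s}{\E W^\theta}\\
&=\frac{\pi\sin\pi a\,\sin\frac{\pi d}\alpha\,\sin\frac{\pi\theta}\alpha\,\cos\frac{\pi(s-\theta/2)}\alpha}
{\cos\frac{\pi\theta}{2\alpha}\,\sin\pi(s-\theta)\,\sin\pi(d+s)\,\sin\frac{\pi s}\alpha\,\sin\frac{\pi(a-s)}\alpha}.
\end{align*}
By \eqref{integrals}, for $0<p<k$,
\[
\int_0^\infty t^{-p-1}w(t)\,dt=\frac{\pi\sin\pi d}{\sin\pi p\,\sin\pi(k-p)} .
\]
Both formulas extend analytically to the corresponding vertical strips. Take $s=a-z$ and $p=s-\theta=d-z$, with $z=d/3+iy$. These points lie in the strips because $a+2d/3<1$. The second transform decays exponentially in $y$. Mellin inversion for $w$ and Fubini's theorem therefore give
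\[
\int_0^\infty w(t)\,Q(t)\,\frac{dt}t=\frac{\pi\sin\pi a\,\sin\pi d\,\sin\frac{\pi d}\alpha\,\sin\frac{\pi\theta}\alpha}{2\cos\frac{\pi\theta}{2\alpha}}\int_\R F\Big(\frac d3+iy\Big)\,dy ,
\]
with $F$ as in \eqref{defF}. Inserting this into \eqref{combined} yields $1\le C\,\Phi(a,d)$.
\end{proof}

\section{Proof of Proposition~\ref{numerics}}\label{sec-estimates}

Throughout this section, $0.4\le a\le0.505$ and $0.318\le d<a$.

\subsection{The bound on $C(a,k)$}

We must show that $C(a,k)\le1.13$ for $k\le0.682$. A coordinate at height $x$ jumps out of the quadrant at rate $\nu(x)$. So the left side of \eqref{green} is the expectation of $\Xi^{-k}$ on the event that the exit is by a jump, where $\Xi$ is the value of the other coordinate at that time. By Jensen's inequality, it suffices to treat $k=0.682$.

Let $\varphi(x,y)=(x+y)^{-k}$ in the open quadrant and $\varphi=0$ elsewhere. Let $\mathcal A$ be the generator of $(L,R)$. By Dynkin's formula, localized to compact subsets of the quadrant, it suffices to prove
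\begin{equation}\label{super}
-\mathcal A\varphi\ge0.885\,e_k,
\end{equation}
since $1/0.885<1.13$. By homogeneity we may assume $x+y=1$.

On functions vanishing on the negative half-line, the generator of $L$ is the Riemann--Liouville derivative of order $\alpha$. It sends $x^n$ to $n!\,x^{n-\alpha}/\Gamma(n+1-\alpha)$. Its contribution to $-\mathcal A\varphi$ is therefore
\[
\nu(x)y^{-k}\,{}_2F_1(1,k;-a;-x/y)=\nu(x)y^{-k}\,(1-x)\,{}_2F_1(1,-a-k;-a;x)=\nu(x)y^{-k}\big(1-x\psi(x)\big),
\]
where
\[
\psi(x)=-\frac ka\,{}_2F_1(1,-a-k;1-a;x).
\]
The first equality is Pfaff's transformation, and the second follows by comparing coefficients. Put $\gamma=k-a\in(0,1/2)$. Then \eqref{super} is equivalent to
\begin{equation}\label{ratio}
\frac{x^\gamma\psi(x)+y^\gamma\psi(y)}{x^{\gamma-1}+y^{\gamma-1}}\le0.115 .
\end{equation}

Since $1<a+k<2$, all Taylor coefficients of $\psi$ of order at least $2$ are negative. Truncate the series after the quadratic term, and take the tangent line of this concave quadratic at $1/2$. This gives $\psi(x)\le\psi_0+\psi_1(x-\frac12)$, where
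\begin{align*}
\psi_0&=k\Big(\frac{-8+5k-k^2}{8a}+\frac{(1+k)(2-k)}{4(1-a)}+\frac{(1+k)(2+k)}{8(2-a)}\Big),\\
\psi_1&=k\Big(\frac{k(3-k)}{2a}+\frac{1-k^2}{1-a}+\frac{(1+k)(2+k)}{2(2-a)}\Big).
\end{align*}
The coefficient $\psi_1$ is positive and convex in $a$. It is less than $2.92$ at $a=0.4$ and at $a=0.505$, and hence throughout. Next, $\partial_a\psi_0>1.6$ from its first term alone, and $\psi_0<0.168$ at $a=0.505$. Hence $\psi_0\le1.6(a-0.4)$.

By symmetry we may write $x=e^\xi/(2\cosh\xi)$ with $\xi\ge0$. Put $r=1/\cosh\xi$. We have $\cosh\gamma\xi\le\cosh(1-\gamma)\xi$ and $\sinh\gamma\xi\le\frac\gamma{1-\gamma}\sinh(1-\gamma)\xi$. So the left side of \eqref{ratio} is at most
\[
\frac{2\psi_0\cosh\gamma\xi+\psi_1\tanh\xi\,\sinh\gamma\xi}{4\cosh\xi\,\cosh(1-\gamma)\xi}
\le0.8\,(a-0.4)\,r+0.73\,\frac\gamma{1-\gamma}\,r(1-r^2).
\]
The right side is convex in $a$, so only the two endpoints matter. For $p\ge0$ and $q>0$, the maximum of $pr+qr(1-r^2)$ over $r\ge0$ is $\frac23(p+q)^{3/2}(3q)^{-1/2}$. At $a=0.4$ this is less than $0.111$. At $a=0.505$ we have $p=0.084$ and $q<0.15701$, and it is less than $0.115$. This proves \eqref{ratio}.

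\subsection{The bound on $\Phi(a,d)$}

Put $a_1=0.505$, $\alpha_1=1.505$, and
\begin{gather*}
A=\frac{\pi d}3,\qquad B=\sin\frac{2\pi d}3,\qquad G=\sqrt{0.78},\qquad
s_1=\sin\pi\Big(a_1+\frac{2d}3\Big),\qquad s_2=\sin\frac{5\pi d}3,\\
\beta_1=\frac{\pi(a-d)}\alpha,\qquad\beta_2=\frac{\pi(a-d/3)}\alpha,\qquad
\beta_3=\frac{\pi(a+d)}{2\alpha},\qquad\beta_4=\beta_3-\frac{\pi d}{3\alpha}.
\end{gather*}
In our range, $A<B<G$ and $s_1\le G^2$, and all the $\beta_i$ lie in $(0,\pi/2)$. Also $\beta_2+\beta_4\le\pi/2$, because $a-d/6\le1/2$.

\emph{Step 1: the integral.}
Let $z=d/3+ir/\pi$. We use
\[
|\sin(x+ir)|^2=\sin^2x+\sinh^2r,\qquad|\cos(x+ir)|^2=\cos^2x+\sinh^2r,\qquad|\sinh r|\ge|r|.
\]
Since $\cos\beta_4\ge\sin\beta_2$, the numerator of $F(z)$ divided by $\sin(\pi(a-z)/\alpha)$ has modulus at most $\cos\beta_4/\sin\beta_2$. The other factors satisfy
\begin{gather*}
\Big|\sin\frac{\pi z}\alpha\Big|\ge\sin\frac{\pi d}{3\alpha}\,\Big(1+\frac{r^2}{A^2}\Big)^{1/2},\qquad
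|\sin\pi(d-z)|^2\ge B^2+r^2,\\
|\sin\pi(a+d-z)\,\sin\pi(2d-z)|\ge s_2\,(s_1^2+r^2)^{1/2}(1+r^2)^{1/2}\ge s_1s_2\Big(1+\frac{r^2}{G^2}\Big).
\end{gather*}
In the last line we used $1/2\le a+2d/3\le a_1+2d/3<1$ and the Cauchy--Schwarz inequality. Substituting $r=Ax$, we are left with the integral
\begin{equation}\label{defJ}
J(d)=\int_\R\frac{dx}{(1+x^2)^{1/2}\,(1+A^2x^2/B^2)\,(1+A^2x^2/G^2)}
=\frac{G^2N(A/B)-B^2N(A/G)}{G^2-B^2},
\end{equation}
where $N(q)=2\operatorname{arcosh}(1/q)/\sqrt{1-q^2}$. Bounding $\sin\pi a$ by $1$ in \eqref{defPhi}, we obtain
\begin{equation}\label{PhiP}
\Phi(a,d)\le\frac{\alpha\sin(\pi/\alpha)}{2\pi}\,P_1P_2,
\end{equation}
where
\[
P_1=\frac{\sin(\pi d/\alpha)}{\sin(\pi d/3\alpha)}\cdot\frac{\sin\pi d}B\cdot\frac{\sin\beta_1}{\sin\beta_2}\cdot J(d),\qquad
P_2=\frac AB\cdot\frac{\cos\beta_4}{\cos\beta_3}\cdot\frac1{s_1s_2}.
\]

\emph{Step 2: monotonicity in $a$.}
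Fix $d$. Both $\alpha\sin(\pi/\alpha)$ and $\sin(\pi d/\alpha)/\sin(\pi d/3\alpha)$ increase with $a$. The only other dependence on $a$ in \eqref{PhiP} is through $\sin\beta_1\cos\beta_4/(\sin\beta_2\cos\beta_3)$. The logarithmic derivative of this quantity is $\pi/\alpha^2$ times
\[
(1+d)\cot\beta_1-\Big(1+\frac d3\Big)\cot\beta_2+\frac{1-d}2(\tan\beta_3-\tan\beta_4)-\frac d3\tan\beta_4 .
\]
This is positive, since $\cot\beta_1\ge\cot\beta_2\ge\tan\beta_4$ and $\beta_3\ge\beta_4$. So we may take $a=a_1$ on the right side of \eqref{PhiP}.

\emph{Step 3: the remaining variable.}
Let $a=a_1$. Each of the four displayed factors of $P_1$ decreases with $d$. For $J$, this is because $A$ and $A/B$ increase. Each of the three displayed factors of $P_2$ increases with $d$. So on an interval $[d_-,d_+]$ we have $P_1P_2\le P_1(d_-)P_2(d_+)$. By \eqref{defJ}, both are elementary functions. The following table gives upper bounds for their values.
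\[
\begin{array}{c|ccccccc}
d_-&0.318&0.33&0.35&0.375&0.40&0.43&0.47\\
d_+&0.33&0.35&0.375&0.40&0.43&0.47&0.505\\\hline
P_1(d_-)&4.61&4.25&3.68&2.98&2.33&1.59&0.70\\
P_2(d_+)&0.90&0.99&1.13&1.33&1.70&2.56&4.13
\end{array}
\]
In each column the product is less than $4.21$. Since $\alpha_1\sin(\pi/\alpha_1)/(2\pi)<0.2083$, we conclude that $\Phi(a,d)\le0.2083\times4.21<0.877$. This completes the proof of Proposition~\ref{numerics}. \qed

\section{Open problems}\label{sec-open}

The main remaining problem is the conjecture of Liu and Zhuang~\cite{LZ}, according to which there is a $\kappa_c<8$ such that the adjacency graph is connected for $\kappa<\kappa_c$ and disconnected for $\kappa>\kappa_c$. Theorem~\ref{main} shows that such a $\kappa_c$ must be at least $6.02$, but it gives no monotonicity in $\kappa$.

Several of our estimates are wasteful. Lemma~\ref{death} compares with the situation in which no bubble is missed, and Step 4 of Lemma~\ref{reverse} discards the heights of $L$ and $R$ above their infima. Sharper versions should enlarge the range, although we see no reason for them to locate the transition. It would also be interesting to know whether there are values of $\kappa$ for which the graph is connected while monotone paths die out.

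Finally, our paths are ordered by their contact times, and not by the times at which their bubbles are completed. So Theorem~\ref{path} does not decide the two stronger properties in~\cite[Section 6]{GP}, namely the existence of paths to infinity with increasing completion times and of Markovian paths to infinity. Gwynne and Pfeffer tentatively suggested $\kappa=6$ as the threshold for both.

\begin{thebibliography}{99}

\bibitem{AS} J.~Aru and A.~Sep\'ulveda. Two-valued local sets of the 2D Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{Ber} J.~Bertoin. \emph{L\'evy processes}. Cambridge University Press, 1996.

\bibitem{CK} N.~Curien and I.~Kortchemski. Random stable looptrees. \emph{Electron. J. Probab.} 19, 2014.

\bibitem{DKM} C.~Doherty, K.~Kavvadias and J.~Miller. Connectivity of the adjacency graph of complementary components of the SLE fan. arXiv:2411.13133.

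\bibitem{DMS} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021. arXiv:1409.7055.

\bibitem{DLG} T.~Duquesne and J.-F.~Le Gall. Random trees, L\'evy processes and spatial branching processes. \emph{Ast\'erisque} 281, 2002.

\bibitem{GP} E.~Gwynne and J.~Pfeffer. Connectivity properties of the adjacency graph of SLE$_\kappa$ bubbles for $\kappa\in(4,8)$. \emph{Ann. Probab.} 48(3):1495--1519, 2020.

\bibitem{Haw} J.~Hawkes. Intersections of Markov random sets. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 37:243--251, 1977.

\bibitem{KMS} K.~Kavvadias, J.~Miller and L.~Schoug. Conformal removability of non-simple Schramm--Loewner evolutions. arXiv:2302.10857.

\bibitem{Kyp} A.~E.~Kyprianou. \emph{Fluctuations of L\'evy processes with applications}. Second edition, Springer, 2014.

\bibitem{LZ} H.~Liu and Z.~Zhuang. Schramm--Loewner evolution contains a topological Sierpi\'nski carpet when $\kappa$ is close to 8. arXiv:2506.09609.

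\end{thebibliography}

\end{document}
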